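\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\C{{\mathbb C}}
\def\M{{\mathcal M}}
\def\U{{\mathcal U}}
\def\W{{\mathcal W}}
\def\SL{{\mathrm{SL}}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rank}{rank}

\title{First integrals and ergodic components in the wind-tree model\\ and in twisted trihexagonal tilings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the ergodic components of the periodic Ehrenfest wind-tree model, for every size of obstacle and almost every direction: they are the level sets of a continuous first integral with values in a two-dimensional torus. This is a case of a general theorem about abelian covers of translation surfaces. We also find the ergodic components of the refractive flow in a two-parameter family of tilings containing the trihexagonal tiling and its deformations.
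\end{abstract}

\section{Introduction}

Place an axis-parallel $a\times b$ rectangle, with $0<a,b<1$, at every point of $\Z^2$, and let a particle move at unit speed in the rest of the plane, bouncing off the rectangles. This is the periodic \emph{wind-tree model}. A particle launched in direction $\theta$ only ever travels in the four directions $\pm\theta$ and $\pi\pm\theta$. We write $\Omega_\theta$ for the corresponding part of the phase space, equipped with Lebesgue measure. For every $(a,b)$ and almost every $\theta$, the flow on $\Omega_\theta$ is recurrent \cite{AH} and has diffusion rate $\frac23$ \cite{DHL,CE}, but it is not ergodic \cite{FU,FH}. We identify its ergodic components.

Say that a continuous function $F$ on the phase space of a flow is a \emph{complete first integral} if $F$ is constant along trajectories and every measurable flow-invariant function agrees almost everywhere with a measurable function of $F$. The level sets of $F$, with the conditional measures of Lebesgue measure, are then exactly the ergodic components.

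\begin{theorem}\label{thm:windtree}
For every $(a,b)$ and almost every $\theta$, the wind-tree flow has a complete first integral $F:\Omega_\theta\to\R^2/\Z^2$. Its level sets are nowhere dense, and translation by a vector of $\Z^2$ changes $F$ by an additive constant.
\end{theorem}

The existence of a first integral is the mechanism behind the non-ergodicity theorem of Fr\k{a}czek and Ulcigrai \cite{FU}; see also \cite{Tu}. What is new is completeness: there is no further conserved quantity, even a measurable one.

The same phenomenon appears in tiling billiards, where a ray crossing an edge of a tiling continues as its own mirror image in that edge. Davis and Hooper \cite{DH} showed that in the trihexagonal tiling almost every direction has just two ergodic components, so that typical rays are dense in regions of infinite area. They asked what happens when the two kinds of triangle have different sizes, and what makes dense regions possible. We allow the triangles to turn as well. Fix $a,b>0$ and $0\le\psi<\frac\pi3$, put $\zeta=e^{2\pi i/3}$, and let $P$ be the convex hexagon whose counter-clockwise edge vectors are
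\begin{equation}\label{eq:edges}
e_0=b,\qquad e_1=a\,e^{i(\pi/3-\psi)},\qquad e_{k+2}=\zeta e_k \quad(k\in\Z/6\Z).
\end{equation}
Translates of $P$ and equilateral triangles of sides $a$ and $b$ form a periodic tiling in which every edge separates a hexagon from a triangle. We call it a \emph{twisted trihexagonal tiling}. The deformations proposed in \cite{DH} are those with $\psi=0$. We now let $\Omega_\theta$ be the part of the phase space swept out by rays whose direction in hexagons is $\theta$ modulo $\frac{2\pi}3$, and we call $\theta$ \emph{twisted} if it lies in $(-\psi,0)$ modulo $\frac\pi3$.

\begin{theorem}[Twisted tilings]\label{thm:tiling}
Fix any $a$, $b$ and $\psi$ as above.
\begin{enumerate}
\item[(a)] For almost every $\theta$ that is not twisted, the flow on $\Omega_\theta$ has exactly two ergodic components, and almost every ray is dense in a region of infinite area.
\item[(b)] For almost every twisted $\theta$, the flow has a complete first integral $F:\Omega_\theta\to\R^2/\Z^2$, and every ray is nowhere dense in the plane.
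\end{enumerate}
\end{theorem}

So changing the sizes of the triangles preserves the behavior found in \cite{DH}, while any twist destroys it in a set of directions of positive measure.

Theorem \ref{thm:windtree} and Theorem \ref{thm:tiling}(b) follow from one result about covers. Let $X$ be a compact translation surface and let $\M$ be the closure of its $\SL(2,\R)$-orbit. Let $H\subset H^1(\,\cdot\,;\R)$ be a flat subbundle over $\M$ that is \emph{rational}, that is, spanned by its integer points $H_\Z$. It determines a connected cover $\hat X\to X$ with deck group $L=\Hom(H_\Z,\Z)$. Suppose that the Kontsevich--Zorich cocycle has no zero Lyapunov exponent on $H$. For almost every direction $\theta$, the stable subspace $E^s\subset H$ then gives a continuous function
\[
G:\hat X\to (E^s)^*,\qquad G(x+\gamma)=G(x)+\gamma|_{E^s}\quad(\gamma\in L),
\]
which is constant along straight lines in direction $\theta$ (Proposition \ref{prop:G}).

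\begin{definition}
A closed Teichm\"uller geodesic in $\M$ is \emph{neutral} if the monodromy of $H$ around it is trivial.
\end{definition}

\begin{theorem}[Completeness]\label{thm:main}
Let $X$ be any compact translation surface, and let $H$ be a non-zero rational flat subbundle over its orbit closure $\M$. Suppose that $H$ has no zero Lyapunov exponent and that $\M$ contains a neutral closed geodesic. Then for almost every direction, $G$ is a complete first integral of the straight-line flow on $\hat X$.
\end{theorem}

A primitive sublattice $W\subset H_\Z$ determines an intermediate cover $X_W=\hat X/W^\perp$, where $W^\perp\subset L$ is the annihilator of $W$. We write $W_\R$ for the span of $W$.

\begin{corollary}\label{cor:sub}
Under the same hypotheses, the following holds for almost every direction. If $W_\R+E^s=H$, then $W^\perp$ embeds discretely in $(E^s)^*$, and $G$ descends to a complete first integral $F:X_W\to (E^s)^*/W^\perp$ with nowhere dense level sets. If moreover $W_\R\cap E^s=0$, the target is a torus of dimension $\dim E^s$.
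\end{corollary}

\begin{example}[Genus two]\label{ex:genus2}
Let $X$ be a square-tiled surface of genus two. Every unramified $\Z$-cover of $X$ defined by a non-zero class of zero holonomy is non-ergodic in almost every direction \cite{FU}. We show in \S\ref{sect:examples} that every connected such cover has a complete circle-valued first integral in almost every direction.
\end{example}

We now describe the proof. Two points with the same value of $G$ stay at moderate distance from each other under renormalization, and we must show that no invariant function separates them. We wait until the renormalized surface follows a neutral closed geodesic for $n$ periods. During that time the cover is renormalized by a single pseudo-Anosov map commuting with the deck group. Two things then happen at different speeds. By the ergodic theorem, typical points drift through the cover by only $o(n)$. On the other hand, unit transversals at distance as large as $n$ can be steered together, so they are crossed by a common band of trajectories. The band is very thin, but its width depends only on $n$, and this is enough for a Lebesgue density argument.

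\subsection{Context and questions}

\subsubsection{Ergodic and non-ergodic covers}
Hubert and Weiss \cite{HuW} proved ergodicity in almost every direction for $\Z$-covers that are lattice surfaces and contain strips, and \cite{DH} builds on their criterion. Ergodicity is also known for typical step-function skew products over interval exchanges \cite{CR,ABT}, and for self-similar flows whose cover is preserved by the renormalizing map \cite{PS,CF}. Lemma \ref{lem:transitive} is a topological version of this last fact.

On the non-ergodic side, Fr\k{a}czek and Ulcigrai \cite{FU} used the fact that stable classes are coboundaries, which goes back to \cite{MMY}, and showed that there are uncountably many ergodic components. Tumarkin \cite{Tu} wrote down explicit invariant functions for the wind-tree model and used them to bound the dimension of orbit closures in self-similar directions. We know of no earlier identification of the components in almost every direction.

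Neutral pseudo-Anosov maps were found by Hooper and Weiss \cite{HW}, and Avila and Hubert \cite{AH} used them to prove recurrence. Proposition \ref{prop:neutral} is a variant of their results. Completeness of $G$ resembles the coincidence condition for Pisot substitutions, where Berth\'e, Steiner and Thuswaldner \cite{BST} also pass from one good periodic point to almost every parameter.

\subsubsection{What remains}
When $W_\R+E^s\neq H$, Theorem \ref{thm:main} says that $X_W$ is ergodic exactly when $W^\perp$ acts ergodically on $(E^s)^*$, with respect to the image under $G$ of the Lebesgue measure class. We do not decide when this happens. We also leave the following open.

\begin{question}
Does Theorem \ref{thm:main} hold without a neutral closed geodesic?
\end{question}

\begin{question}
Is the closure of a typical wind-tree trajectory an entire level set of $F$?
\end{question}

\subsection{Outline of paper}
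\begin{itemize}
\item In \S\ref{sect:basic}, we fix notation and construct $G$.
\item In \S\ref{sect:tiling}, we reduce the twisted tilings to covers of translation surfaces.
\item In \S\ref{sect:neutral}, we find neutral closed geodesics and study the cover along them.
\item In \S\ref{sect:proof}, we prove Theorem \ref{thm:main} and Corollary \ref{cor:sub}.
\item In \S\ref{sect:examples}, we deduce Theorems \ref{thm:windtree} and \ref{thm:tiling}.
\end{itemize}

\section{Definitions and basic observations}\label{sect:basic}

\subsection{Generic directions}
Our compact surfaces have unit area and carry a level three structure, so that strata are manifolds and automorphisms can be followed along deformations. If $\M$ has self-intersections, we replace it by the manifold that is immersed onto it. The Teichm\"uller flow is $g_t=\mathrm{diag}(e^t,e^{-t})$. We always rotate $X$ so that the direction $\theta$ is vertical, and we put $X_t=g_tX$. The surfaces $X_t$ have the same underlying set, and so do their covers. We write $\|v\|_Z$ for the Hodge norm on a surface $Z$, and $\|v\|_t$ when $Z=X_t$. By \cite{Fo},
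\begin{equation}\label{eq:hodge}
\|v\|_t\le e^{|t-s|}\,\|v\|_s .
\end{equation}

\begin{theorem}[\cite{EM,EMM,CE}]\label{thm:CE}
In period coordinates, the cone over $\M$ is locally $T+iT$ for a real subspace $T$, and $\M$ carries a $g_t$-ergodic invariant probability measure $\nu$ in the Lebesgue class. For almost every direction, the ray $(X_t)_{t\ge0}$ equidistributes with respect to $\nu$ and satisfies the conclusion of the Oseledets theorem on $H$, with the Lyapunov exponents of $\nu$.
\end{theorem}

Equidistribution passes to the finite covers we use, because a limit measure upstairs is invariant and absolutely continuous with respect to an ergodic one. We call a direction \emph{generic} if these conclusions hold and there is no saddle connection in that direction. The flow on $X$ is then minimal.

Assume that $H$ has no zero exponent. In a generic direction, let $E^s\subset H$ be the space of vectors whose norm decays exponentially along the ray. It contains no non-zero integer vector, since the ray returns to a compact set. For $\nu$-almost every $Z$ we also have the Oseledets splitting $H=E^s(Z)\oplus E^u(Z)$.

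\subsection{Position in the cover}
For $Z\in\M$, integrating harmonic representatives of the classes in $H$ gives a continuous map
\[
A_Z:\hat Z\to H^*,\qquad A_Z(x+\gamma)=A_Z(x)+\gamma ,
\]
defined up to an additive constant. It depends continuously on $Z$. We write $A_Zv$ for the real function $x\mapsto A_Z(x)(v)$. As $Z$ ranges over a compact set $K$, these maps are uniform quasi-isometries:
\begin{equation}\label{eq:qi}
\|A_Z(x)-A_Z(y)\|_Z\le C_K\big(1+d(x,y)\big),\qquad d(x,y)\le C_K\big(1+\|A_Z(x)-A_Z(y)\|_Z\big).
\end{equation}
Along a geodesic we write $A_t$ for the map at time $t$. Each difference $A_t-A_s$ descends to the compact surface, and we choose the constants so that all these differences have mean zero. We write $\osc$ for the supremum of a function minus its infimum.

\begin{lemma}\label{lem:step}
If $X_s$ and $X_t$ lie in a compact set $K$, then $\osc(A_tv-A_sv)\le C_K\,e^{2|t-s|}\|v\|_s$.
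\end{lemma}

\begin{proof}
Any two points are joined by a path of bounded length in $X_s$. Its length in $X_t$ is larger by a factor of at most $e^{|t-s|}$. Apply \eqref{eq:qi} on both surfaces, and then \eqref{eq:hodge}.
\end{proof}

\subsection{The first integral}

\begin{proposition}\label{prop:G}
In a generic direction, each $v\in E^s$ has a continuous function $G_v:\hat X\to\R$ that is constant on vertical segments and satisfies $G_v(x+\gamma)=G_v(x)+\gamma(v)$. These properties determine $G_v$ up to a constant.
\end{proposition}

\begin{proof}
By equidistribution, there are return times $t_j$ to a compact set with $1\le t_{j+1}-t_j=o(t_j)$. Since $\|v\|_t$ decays exponentially, Lemma \ref{lem:step} shows that $A_{t_j}v$ converges uniformly. Call the limit $G_v$. A given vertical segment has length at most one in $X_{t_j}$ for large $j$, so by \eqref{eq:qi} the function $A_{t_j}v$ varies on it by $O(\|v\|_{t_j})\to0$. The difference of two functions with the stated properties is a continuous invariant function on $X$, and so is constant by minimality.
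\end{proof}

The limits just constructed are linear in $v$, and we define $G(x)(v)=G_v(x)$. The construction also applies to $\nu$-almost every $Z$. In backward time it gives functions $G^u_v$, for $v\in E^u(Z)$, that are constant on horizontal segments. We measure the size of the corrections by
\[
Q^+(Z)=\sup_{v\in E^s(Z),\ \|v\|_Z=1}\osc(G_v-A_Zv),\qquad
Q^-(Z)=\sup_{v\in E^u(Z),\ \|v\|_Z=1}\osc(G^u_v-A_Zv).
\]
Both are finite almost everywhere.

\section{From the twisted tilings to translation surfaces}\label{sect:tiling}

\subsection{Folding}
Center the hexagon $P$ at the origin. Let $E_k$ be its edge from the vertex $z_k$ to $z_{k+1}=z_k+e_k$, and let $w_k$ be the center of the other hexagon at $z_k$. The three hexagons around a triangle are permuted by a rotation of order three, so $w_{k+1}=e^{i\pi/3}w_k$. Let $\Lambda$ be the lattice generated by the $w_k$, and let $\Gamma$ be the group of symmetries $z\mapsto\zeta^jz+w$ with $w\in\Lambda$. This group acts simply transitively on pairs consisting of a hexagon and a direction in $\theta+\frac{2\pi}3\Z$.

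We follow a ray by folding along each edge it crosses, as in \cite{DH}. Suppose the ray travels through $P$ in direction $\theta$ and leaves through $E_k$. The adjacent triangle folds onto the equilateral triangle with base $E_k$ and apex
\[
p_k=z_k+e^{i\pi/3}e_k=z_k-e_{k-2}.
\]
The folded ray runs backward along its own line until it meets one of the other two sides of this triangle. It then runs forward through the next hexagon, which has been folded onto a translate of $P$. The side $[z_{k+1},p_k]$ has vector $e_{k+2}$ and is the edge $E_{k+2}$ of that translate. Likewise the side $[p_k,z_k]$ is the edge $E_{k-2}$. In these two cases, the element of $\Gamma$ carrying $(P,\theta)$ to the next hexagon and direction is, respectively,
\begin{equation}\label{eq:gamma}
\gamma_k^+(z)=\zeta z+w_{k+1}\qquad\text{or}\qquad \gamma_k^-(z)=\zeta^2z+w_k .
\end{equation}
Thus the return map to the edges through which rays enter hexagons is a $\Gamma$-valued skew product over an interval exchange.

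Rotation by $\frac{2\pi}3$ and time reversal reduce every direction not parallel to an edge to one in $(\frac\pi3,\frac{2\pi}3-\psi)$, which is not twisted, or one in $(\frac\pi3-\psi,\frac\pi3)$, which is.

\subsection{Directions that are not twisted}

\begin{proposition}\label{prop:untwisted}
For $\theta\in(\frac\pi3,\frac{2\pi}3-\psi)$, the return map splits into two skew products over exchanges of two intervals. Each is isomorphic to the corresponding one for the trihexagonal tiling in some direction, and this direction depends on $\theta$ by a local diffeomorphism.
\end{proposition}

\begin{proof}
Let $l_k$ be the width of $e_k$ transverse to $\theta$. From left to right, rays leave $P$ through $E_4,E_3,E_2$ and enter through $E_5,E_0,E_1$. By the folding rule, $E_3$ splits into a left part sent to $E_5$ and a right part sent to $E_1$. The edges $E_4$ and $E_2$ are sent to the left and right parts of $E_0$. So intervals of lengths $(l_4,l_5,l_1,l_2)$ are rearranged in the order $(l_5,l_4,l_2,l_1)$, and the left and right halves are invariant.

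The skewing elements are $(\gamma_4^+,\gamma_3^+)$ on the left and $(\gamma_3^-,\gamma_2^-)$ on the right. By \eqref{eq:gamma}, they do not depend on $a$, $b$ or $\psi$, up to a similarity of $\Lambda$. Each half is therefore determined by one ratio, $l_4/l_5$ or $l_1/l_2$. These ratios are non-constant M\"obius functions of $\cot\theta$, and for the trihexagonal tiling each of them takes every positive value.
\end{proof}

\subsection{Twisted directions}
Let $\psi>0$ and $\theta\in(\frac\pi3-\psi,\frac\pi3)$. Now rays leave $P$ only through $E_2$ and $E_3$. Removing the two corresponding folded triangles from $P$ leaves the octagon
\[
z_4,\ z_5,\ z_0,\ z_1,\ z_2,\ p_2,\ z_3,\ p_3,
\qquad\text{with edge vectors}\qquad
e_4,\ e_5,\ e_0,\ e_1,\ -e_0,\ -e_4,\ -e_1,\ -e_5 .
\]
Since $p_2=z_0+e_1$ and $p_3=z_0-e_4$, it is the union of three parallelograms meeting at $z_0$, whose angles there are $\frac\pi3-\psi$, $\psi$ and $\frac\pi3-\psi$. Gluing $e_k$ to $-e_k$ identifies all eight vertices and gives a translation surface $M\in\mathcal H(2)$. It does not depend on $\theta$.

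\begin{proposition}\label{prop:twisted}
There is a connected unramified $\Gamma$-cover $\tilde M\to M$ such that, for every $\theta\in(\frac\pi3-\psi,\frac\pi3)$, the flow on $\Omega_\theta$ and the straight-line flow on $\tilde M$ in direction $\theta$ have cross sections with the same return map.
\end{proposition}

\begin{proof}
A folded ray runs forward to $E_2$ or $E_3$ and then back to one of the four new sides. The net result is a straight crossing of the octagon. So we take copies of the octagon indexed by $\Gamma$, and multiply the index on the right by $h_k$ when crossing the side glued to $E_k$, where
\[
h_4=\gamma_2^+,\qquad h_0=\gamma_2^-,\qquad h_5=\gamma_3^+,\qquad h_1=\gamma_3^- .
\]
The monodromy around the cone point is $h_4^{-1}h_1h_0h_1^{-1}h_5h_0^{-1}h_4h_5^{-1}$. By \eqref{eq:gamma}, this is the translation by $(\zeta-1)(w_2-w_3+w_4)=0$, so the cover is unramified. Finally $h_4h_5^{-1}$ is the translation by $w_3-w_4$, a shortest vector of $\Lambda$. Together with $h_4$ it generates $\Gamma$, so the cover is connected.
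\end{proof}

\section{Neutral symmetries}\label{sect:neutral}

\subsection{Existence}

\begin{proposition}\label{prop:neutral}
Suppose that $\M$ contains a Teichm\"uller curve and that $H$ is a direct sum of flat subbundles $H_i$, each symplectically orthogonal to the tautological plane. Suppose that each $H_i$ is either rational of rank two, or has monodromy in a discrete subgroup of $\mathrm U(1,1)$ acting on $\C^2$. Then $\M$ contains a neutral closed geodesic.
\end{proposition}

\begin{proof}
Let $\Pi\subset\SL(2,\R)$ be a torsion-free lattice uniformizing the curve, and let $\rho_i$ be its monodromy on $H_i$. In both cases $\rho_i(\Pi)$ has $O(R^2)$ elements of norm at most $R$. By \cite{Fo}, the top exponent of $H_i$ over the curve is smaller than some $\lambda<1$.

Fix a surface on the curve. For arbitrarily large $t$, there is a set of directions, of measure bounded below, whose rays lie in a fixed compact set at time $t$ and have cocycle norm at most $e^{\lambda t}$ on $H_i$. Their endpoints fill a definite proportion of a hyperbolic circle of length comparable to $e^{2t}$. This gives at least $ce^{2t}$ elements of $\Pi$ whose images under $\rho_i$ have norm $O(e^{\lambda t})$. There are only $O(e^{2\lambda t})$ possible images, so $\ker\rho_i$ is non-trivial.

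Non-trivial normal subgroups of $\Pi$ are non-elementary. Any two of them therefore contain a pair of non-commuting elements, one from each, whose commutator lies in both. So $\bigcap_i\ker\rho_i$ is non-elementary and contains a hyperbolic element.
\end{proof}

\subsection{Joining transversals}
From now on, $Y$ is a surface on a neutral closed geodesic. A period $\ell$ of this geodesic corresponds to an affine pseudo-Anosov map $\phi$ of $Y$ with derivative $g_\ell$. It acts trivially on $H$, so its lifts to $\hat Y$ commute with $L$. We may replace $\ell$ by any multiple.

Horizontal segments are taken to be open and free of singularities. We say that two of them are \emph{joined with width $r$} if there is an immersed rectangle of width $r$, free of singularities, with one horizontal side in each.

\begin{lemma}\label{lem:transitive}
Any two horizontal segments in $\hat Y$ are joined with some positive width.
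\end{lemma}

\begin{proof}
After passing to a power, choose a regular fixed point $y$ of $\phi$ and a lift $\hat\phi$ fixing a lift $\hat y$. Then $\hat\phi$ fixes every $\hat y+\gamma$. The horizontal and vertical leaves through $y$ are non-singular and dense. Let $S\subset L$ be the set of $\gamma$ such that the horizontal leaf of $\hat y$ meets the vertical leaf of $\hat y+\gamma$. Long segments of the two leaves through $y$ form a graph that fills $Y$, and the homology of this graph is generated by loops made of one horizontal and one vertical segment starting at $y$. Hence $S$ generates the group $L$.

For a horizontal segment $I\subset\hat Y$, let $S(I)$ be the set of $\gamma$ such that $I$ meets the vertical leaf of $\hat y+\gamma$. It is non-empty by density. If $\gamma\in S(I)$, then $\hat\phi^n(I)$ converges to the horizontal leaf of $\hat y+\gamma$. So for $\sigma\in S$ and large $n$, it meets the vertical leaf of $\hat y+\gamma+\sigma$. That leaf is $\hat\phi$-invariant, so $I$ meets it too. Thus $S(I)+S\subset S(I)$.

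Since $S$ generates the abelian group $L$, any two translates of the semigroup generated by $S$ intersect. So any two segments meet a common non-singular vertical leaf, which we thicken to a rectangle.
\end{proof}

On a small neighborhood $\U$ of $Y$ in $\M$, we identify all fibers of $H$ with the fiber over $Y$, and we write $|\cdot|$ for $\|\cdot\|_Y$. If $\U$ is small enough, depending on $\ell$, then whenever $Z$ and $g_\ell Z$ both lie in $\U$, the monodromy from one to the other is the identity. We say that $Z$ \emph{follows $Y$ for $n$ periods} if $g_{j\ell}Z\in\U$ for $0\le j\le n$.

\begin{lemma}[Steering]\label{lem:steer}
The period $\ell$ and the neighborhood $\U$ can be chosen so that the following holds for all $n\geq1$. Suppose that $Z$ follows $Y$ for $n$ periods and that $x,x'\in\hat Z$ satisfy $|A_Z(x)-A_Z(x')|\le n$. Then any horizontal segments $I\ni x$ and $I'\ni x'$ of unit length are joined with width $e^{-n\ell}$.
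\end{lemma}

\begin{proof}
There is a finite set $B\subset L$ such that, for every $n$, every vector of norm at most $n$ lies within bounded distance of a sum of $n-1$ elements of $B$. By \eqref{eq:qi}, we can choose $R$, uniformly for surfaces near $Y$, with two properties. First, $d(I,I'+\gamma)\le R$ for some such sum $\gamma=\gamma_1+\dots+\gamma_{n-1}$. Second, elements of $B$ move every point by at most $R-2$.

We claim that there is a $k$ such that, on all surfaces close enough to $Y$, unit horizontal segments at distance at most $R$ in the cover are joined with width $1/k$ by a rectangle of height at most $k$. Otherwise, take a sequence of counterexamples on surfaces converging to $Y$, translated by $L$ into a bounded set. Along a subsequence, the two segments contain subsegments converging to horizontal segments in $\hat Y$. These are joined by Lemma \ref{lem:transitive}, and the joining rectangle persists on nearby surfaces. This is a contradiction. Choose $\ell$ with $e^\ell\ge k$, and then choose $\U$.

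By the claim, there are $J\subset I$ and $J'\subset I'$ such that $J$ and $J'+\gamma$ are the horizontal sides of a rectangle of width $e^{-\ell}$ and height at most $e^\ell$. On $g_\ell\hat Z$, these two segments have unit length and are at distance at most one. Since the monodromy is trivial, $J$ and $J'+\gamma-\gamma_{n-1}$ are at distance at most $R$ there. We repeat this step, removing one $\gamma_i$ each time. On $g_{(n-1)\ell}\hat Z$ we obtain unit subsegments of $I$ and of $I'$ itself at distance at most $R$. They are joined there with width $e^{-\ell}$, which is width $e^{-n\ell}$ on $\hat Z$.
\end{proof}

We fix this $\ell$ and $\U$ for the rest of the paper.

\begin{lemma}[Slow drift]\label{lem:drift}
For every $\epsilon>0$ there are an integer $m\ge 1$ and a neighborhood of the neutral geodesic in which every $Z$ satisfies
\[
\int_Z\|A_{m\ell}-A_0\|_Z<\epsilon m ,
\]
where the integral is with respect to area and time is measured along the geodesic through $Z$.
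\end{lemma}

\begin{proof}
On $Y$, the function $u=A_Y\circ\hat\phi-A_Y$ is continuous and descends to $Y$. The difference $A_{m\ell}-A_0$ equals $\sum_{j<m}u\circ\phi^j$ minus its mean. Since $\phi$ is ergodic for area, its $L^1$ norm is $o(m)$. Moving the starting point along the closed geodesic changes the function by a bounded amount, so the estimate holds uniformly along the geodesic. For fixed $m$ it is an open condition.
\end{proof}

\section{Completeness of the first integral}\label{sect:proof}

We need times at which the ray follows $Y$ for $n$ periods while the corrections from the past and from the future are both small compared with $n$. We first find such surfaces for the measure $\nu$, and then find them along the ray.

\subsection{Good surfaces have positive measure}

\begin{proposition}\label{prop:window}
There is a constant $C_0$ with the following property. For every $\epsilon>0$ there are an $n$ and a set $\W\subset\M$ with $\nu(\W)>0$, such that every $Z\in\W$ satisfies:
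\begin{enumerate}
\item[(i)] $Z$ follows $Y$ for $n$ periods;
\item[(ii)] $\int_Z|A_{n\ell}-A_0|<\epsilon n$;
\item[(iii)] both projections of the splitting $H=E^s(Z)\oplus E^u(Z)$ have norm less than $C_0$;
\item[(iv)] $Q^-(Z)<\epsilon n$ and $Q^+(g_{n\ell}Z)<\epsilon n$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write surfaces near $Y$ as $(\xi,\eta)\in T\times T$, using the real and imaginary parts of their periods. We rescale to unit area whenever necessary. Two such surfaces with the same $\xi$ are related by a piecewise affine map of the form $(x,y)\mapsto(x,cx+dy)$ on each triangle. This map preserves vertical leaves, and it remains uniformly bi-Lipschitz after conjugation by $g_t$ for $t\ge0$. So the two surfaces have the same space $E^s$, and the map identifies their functions $G_v$. Thus $E^s$ depends only on $\xi$, and a bound for $Q^+$ at one value of $\eta$ gives a bound at all nearby values. The same holds for $E^u$ and $Q^-$ with $\xi$ and $\eta$ exchanged.

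For almost every $(\xi,\eta)$, the spaces $E^s(\xi)$ and $E^u(\eta)$ are complementary. Choose a complementary pair in the support of their joint distribution. Taking preimages of small neighborhoods of these two spaces, we obtain sets $\mathcal F,\mathcal P\subset T$ of positive measure, as close as we like to $\xi_Y$ and $\eta_Y$, and a constant $C_0$, with the following properties. The projections of $E^s(\xi)\oplus E^u(\eta)$ have norm less than $C_0$ for $\xi\in\mathcal F$ and $\eta\in\mathcal P$. Also, after passing to subsets, $Q^+$ is bounded where $\xi\in\mathcal F$, and $Q^-$ is bounded where $\eta\in\mathcal P$.

In these coordinates, $g_\ell$ is the map $(\xi,\eta)\mapsto(e^\ell\Phi\xi,\,e^{-\ell}\Phi\eta)$, where $\Phi$ is the monodromy on $T$. The vectors $\xi_Y$ and $\eta_Y$ are eigenvectors of $\Phi$ with eigenvalues $e^{-\ell}$ and $e^\ell$. These eigenvalues are simple, and all others have modulus strictly between them \cite{Mc1}. For $\xi\in\mathcal F$ and $\eta\in\mathcal P$, put
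\[
Z_j=\big((e^\ell\Phi)^{j-n}\xi,\ (e^{-\ell}\Phi)^j\eta\big),\qquad 0\le j\le n .
\]
The matrices appearing here are bounded independently of $j$ and $n$. So if $\mathcal F$ and $\mathcal P$ were chosen close enough to $\xi_Y$ and $\eta_Y$, all the $Z_j$ lie in $\U$, and $Z_j=g_{j\ell}Z_0$. Let $\W$ be the set of surfaces $Z_0$. It has positive measure and satisfies (i).

Since the monodromy on $H$ is trivial, $E^s(Z_0)=E^s(Z_n)=E^s(\xi)$, while $E^u(Z_0)=E^u(\eta)$. This gives (iii). The quantities in (iv) are bounded independently of $n$, so (iv) holds for large $n$.

Finally, $Z_j$ approaches the closed geodesic as $\min(j,n-j)\to\infty$, uniformly in $\xi$ and $\eta$. We may therefore cover all but a bounded number of the $n$ periods by blocks to which Lemma \ref{lem:drift} applies. Each remaining period contributes a bounded amount, by Lemma \ref{lem:step}. So the integral in (ii) is $o(n)$, uniformly on $\W$.
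\end{proof}

\subsection{Good surfaces along the ray}
Fix a generic direction and any complement $U$ to $E^s$ in $H$. By the Oseledets theorem, $U$ is uniformly expanded:
\begin{equation}\label{eq:expand}
\sup_{0\ne v\in U}\|v\|_0/\|v\|_t\longrightarrow0\qquad\text{as }t\to\infty .
\end{equation}
Let $\mathcal G$ be the bundle over $\M$ of pairs of subspaces of $H$ with the dimensions of $E^s$ and $U$. Let $\hat\nu$ be the image of $\nu$ under $Z\mapsto(Z,E^s(Z),E^u(Z))$.

\begin{lemma}\label{lem:lift}
The path $(X_t,E^s,U)$ equidistributes in $\mathcal G$ with respect to $\hat\nu$.
\end{lemma}

\begin{proof}
The fibers of $\mathcal G$ are compact, so any limit of the empirical measures is an invariant probability measure projecting to $\nu$. The logarithm of the Jacobian of $g_1$ on the first subspace is bounded and continuous. Its integral is therefore the volume growth rate of $E^s$ along the ray, which is the sum of the negative exponents. For $\nu$-almost every $Z$, every subspace of this dimension other than $E^s(Z)$ has a strictly larger growth rate. By the Birkhoff theorem, the first subspace is almost surely $E^s(Z)$. The volume growth rate of $U$ along the ray is the sum of the positive exponents, so the same argument in backward time identifies the second subspace with $E^u(Z)$.
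\end{proof}

\begin{lemma}[Tails]\label{lem:tail}
Let $\delta>0$. For all large $N$, the set of times $t$ at which
\[
\osc(G_v-A_{t+N}v)\le\delta\|v\|_t\quad(v\in E^s)
\qquad\text{and}\qquad
\osc(A_{t-N}v-A_0v)\le\delta\|v\|_t\quad(v\in U)
\]
has lower density at least $1-\delta$.
\end{lemma}

\begin{proof}
Let $0<\lambda<1$ be smaller than the absolute value of every exponent, and put $\beta=\lambda/16$. Given a compact set $K\ni X_0$ and $R>0$, call $t$ \emph{regular} if $X_t\in K$ and
\[
\|v\|_{t+R}\le e^{-\lambda R}\|v\|_t\quad(v\in E^s),\qquad \|v\|_{t-R}\le e^{-\lambda R}\|v\|_t\quad(v\in U).
\]
By Lemma \ref{lem:lift}, the irregular times have arbitrarily small upper density when $K$ and $R$ are large. By the Hardy--Littlewood maximal inequality, we can then fix $K$ and $R$ so that, for every $N$, all $t$ outside a set of upper density $\delta$ have two properties. The times $t\pm N$ are regular, and in every interval of $[0,\infty)$ containing $t$ the proportion of irregular times is at most $\beta$.

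Take such a $t$ and $v\in E^s$. Cover $[t,t+\tau]$ successively by irregular times and by intervals of length $R$ starting at regular times. Using \eqref{eq:hodge} on the irregular times and on a final incomplete interval, we get
\[
\|v\|_{t+\tau}\le e^{2R-\lambda\tau/2}\|v\|_t .
\]
There are also regular times $t+\tau_j$ with $\tau_0=N$ and $1\le\tau_{j+1}-\tau_j\le1+2\beta(\tau_j+1)$, since a longer gap would contain too many irregular times. By Lemma \ref{lem:step},
\[
\sum_j\osc\big(A_{t+\tau_{j+1}}v-A_{t+\tau_j}v\big)\le C_{K,R}\sum_j e^{-\lambda\tau_j/4}\|v\|_t\le C'_{K,R}\,e^{-\lambda N/4}\|v\|_t .
\]
As in Proposition \ref{prop:G}, the functions $A_{t+\tau_j}v$ converge to $G_v$, up to a constant. This proves the first inequality for large $N$. The second is proved in the same way, going backward from $t-N$ and ending at time $0$.
\end{proof}

\begin{proposition}\label{prop:times}
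Let $\epsilon$ and $n$ be as in Proposition \ref{prop:window}. There are arbitrarily large $t$ such that $X_t$ satisfies (i) and (ii), the splitting $E^s\oplus U$ satisfies (iii) at $X_t$, and
\begin{equation}\label{eq:times}
\osc(G_v-A_{t+n\ell}v)\le3\epsilon n\|v\|_{t+n\ell}\quad(v\in E^s),\qquad
\osc(A_tv-A_0v)\le3\epsilon n\|v\|_t\quad(v\in U).
\end{equation}
\end{proposition}

\begin{proof}
Let $\mathcal O_N\subset\mathcal G$ consist of the triples $(Z,E,E')$ satisfying (i), (ii), the bound (iii) for $E\oplus E'$, and
\[
\osc(A_{n\ell+N}v-A_{n\ell}v)<2\epsilon n\|v\|_{n\ell}\quad(0\ne v\in E),\qquad
\osc(A_0v-A_{-N}v)<2\epsilon n\|v\|_0\quad(0\ne v\in E').
\]
Here time is measured along the geodesic through $Z$. This set is open.

For $v\in E^s(Z)$ we have $\osc(G_v-A_Nv)\le Q^+(g_NZ)\|v\|_N$. By invariance of $\nu$, the right side tends to zero in measure as $N\to\infty$, uniformly over unit vectors $v$. The same holds in backward time. So by (iv), $\hat\nu(\mathcal O_N)\ge\nu(\W)/2$ for all large $N$. By Lemma \ref{lem:lift}, the ray visits $\mathcal O_N$ with at least this lower density. Now apply Lemma \ref{lem:tail} at the times $t$ and $t+n\ell$, with $\delta<\min(\epsilon,\nu(\W)/5)$.
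\end{proof}

\subsection{Proof of completeness}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix a generic direction, and let $f:\hat X\to\{0,1\}$ be a measurable invariant function. We may assume that $f$ is exactly constant along trajectories that miss the singularities. Choose a probability measure $\mu$ on $\hat X$ that is equivalent to area and projects to area on $X$. Choose a random pair $(x,x')$ as follows: pick a value of $G$ according to $G_*\mu$, and then pick $x$ and $x'$ independently from the conditional measure on that level set. Both points have law $\mu$, and $G(x)=G(x')$. It suffices to show that $f(x)=f(x')$ almost surely.

Let $\epsilon>0$, and let $t$ run through a sequence of times tending to infinity given by Proposition \ref{prop:times}. Put $D_t=A_{t+n\ell}-A_t$. By (ii) and Markov's inequality, the event
\begin{equation}\label{eq:event}
|D_t(x)|\le\sqrt\epsilon\,n\qquad\text{and}\qquad|D_t(x')|\le\sqrt\epsilon\,n
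\end{equation}
has probability at least $1-2\sqrt\epsilon$. So with at least this probability it occurs for infinitely many $t$ in our sequence. Consider such a pair and such a $t$. Below, $C$ denotes constants independent of $\epsilon$, $n$ and $t$. The norms $\|\cdot\|_t$ and $\|\cdot\|_{t+n\ell}$ are uniformly comparable to $|\cdot|$, by (i).

If $v\in E^s$ and $|v|\le1$, then $G_v(x)=G_v(x')$, so \eqref{eq:times} and \eqref{eq:event} give
\[
|A_tv(x)-A_tv(x')|\le C\epsilon n+2\sqrt\epsilon\,n .
\]
If $v\in U$ and $|v|\le1$, then \eqref{eq:times} gives
\[
|A_tv(x)-A_tv(x')|\le C\epsilon n+|A_0v(x)-A_0v(x')| ,
\]
and the last term tends to zero as $t\to\infty$, by \eqref{eq:expand}. Using (iii), we conclude that for large $t$,
\[
|A_t(x)-A_t(x')|\le C\sqrt\epsilon\,n\le n ,
\]
provided $\epsilon$ is small. By Lemma \ref{lem:steer}, the unit horizontal segments of $\hat X_t$ centered at $x$ and $x'$ are joined with width $e^{-n\ell}$.

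On $\hat X$ these segments have length $e^{-t}$. The joining rectangle occupies the fixed proportion $e^{-n\ell}$ of each, and $f$ takes the same values on its two horizontal sides. Almost surely, $x$ and $x'$ are Lebesgue points of $f$ along their horizontal lines. Letting $t\to\infty$ gives $f(x)=f(x')$. This holds with probability at least $1-2\sqrt\epsilon$, and $\epsilon$ was arbitrary.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:sub}]
A functional vanishing on both $W_\R$ and $E^s$ is zero. So restriction embeds the span of $W^\perp$ in $(E^s)^*$, and $W^\perp$ has discrete image. If $W_\R\cap E^s=0$, then $\rank W^\perp=\dim E^s$ and the quotient is a torus. An invariant function on $X_W$ lifts to a $W^\perp$-invariant function of $G$, so it is a function of $F$.

The level sets of $F$ are closed. If one had interior, then $G$ would be constant on an open set. By minimality, every regular point of $\hat X$ lies on a trajectory meeting a translate of that set under $L$. So $G$ would take only countably many values. Being continuous on a connected space, it would be constant, which contradicts its equivariance.
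\end{proof}

\section{Ergodic components of the examples}\label{sect:examples}

By McMullen's classification \cite{Mc2}, an orbit closure in $\mathcal H(2)$ is either a Teichm\"uller curve or the whole stratum. So the orbit closure of any unramified finite cover of a surface in $\mathcal H(2)$ contains a Teichm\"uller curve.

\begin{proof}[Proof of Theorem \ref{thm:windtree}]
We use the following facts from \cite{DHL}. The flow on $\Omega_\theta$ is the straight-line flow on a connected $\Z^2$-cover of a genus five surface $X(a,b)$. This surface is an unramified $(\Z/2\Z)^2$-cover of a surface in $\mathcal H(2)$. The $\Z^2$-cover is defined by integer classes $f_1\in H_1$ and $f_2\in H_2$, where $H_1$ and $H_2$ are the eigenspaces in cohomology of two different non-trivial characters of $(\Z/2\Z)^2$. Each $H_i$ is rational of rank two, with exponents $\pm\frac23$ for every $(a,b)$.

Put $H=H_1\oplus H_2$ and $W=\Z f_1\oplus\Z f_2$. The sublattice $W$ is primitive because the cover is connected. Proposition \ref{prop:neutral} gives a neutral closed geodesic. In a generic direction, $E^s$ meets each $H_i$ in a line, which does not contain the integer vector $f_i$. So $H=W_\R\oplus E^s$, and Corollary \ref{cor:sub} gives a complete first integral with values in a two-dimensional torus. Its behavior under translations follows from the equivariance of $G$.
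\end{proof}

Example \ref{ex:genus2} is proved in the same way. There $H$ is the space of classes of zero holonomy, which is rational of rank two and has exponents $\pm\frac13$ or $\pm\frac12$ \cite{Ba}.

\begin{proof}[Proof of Theorem \ref{thm:tiling}]
By \cite[Theorem 1.2]{DH}, the clockwise and counter-clockwise flows of the trihexagonal tiling are each ergodic in almost every direction. These are the two halves in Proposition \ref{prop:untwisted}. So for almost every direction that is not twisted, there are exactly two ergodic components. Almost every ray is dense in its component, whose projection to the plane contains a periodic open set. This proves (a).

For (b), let $\tilde M$ be the cover in Proposition \ref{prop:twisted}, and put $X=\tilde M/\Lambda$. This is an unramified cyclic triple cover of $M$, lying in $\mathcal H(2,2,2)$. Let $\tau$ generate its deck group, and let $H=\ker(1+\tau+\tau^2)\subset H^1(X;\R)$. This bundle is rational of rank four, and $\tau$ makes it a complex plane. By Riemann--Roch, each non-trivial character of the deck group occurs once among the holomorphic one-forms. So the intersection form gives a Hermitian form of signature $(1,1)$ on $H$, the monodromy is discrete in $\mathrm U(1,1)$, and Proposition \ref{prop:neutral} applies.

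The exponents of $H$ are $\lambda,\lambda,-\lambda,-\lambda$ for some $\lambda\ge0$, which we now compute. Let $p$ be the zero of the one-form on $M$, and let $\chi$ be the line bundle of order three defining $X$. The spin parity of $X$ is that of
\[
h^0(p)+h^0(p+\chi)+h^0(p-\chi).
\]
The first term is one and the other two are equal by Serre duality, so $X$ lies in the odd component. Chen and M\"oller \cite{CM} showed that the sum of the non-negative exponents is $2$ for every Teichm\"uller curve in this component. If the orbit of $M$ is dense in $\mathcal H(2)$, then $\M$ is a limit of Teichm\"uller curves \cite{EMM}, and the sum is again $2$ by continuity of exponents \cite{BEW}. The exponents coming from $M$ are $1$ and $\frac13$ \cite{Ba}. Hence $\lambda=\frac13$.

The cover $\tilde M\to X$ is $X_W$ for the primitive sublattice $W=\Hom(\Lambda,\Z)$. The map $\tau$ acts on $W$ as a rotation of order three, so $W_\R$ is a complex line in $H$. The space $E^s$ is also a complex line, and it contains no non-zero integer vector. So $H=W_\R\oplus E^s$, and Corollary \ref{cor:sub} gives a complete first integral on $\tilde M$ with values in a two-dimensional torus.

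We transfer it to $\Omega_\theta$ by evaluating it at the point where a ray last entered a hexagon. The result is continuous, because the four entry edges form a connected path in $\tilde M$. It is complete, because the two flows have the same return map. Each ray lies in a level set, and a level set is closed and nowhere dense in each of the finitely many sheets of $\Omega_\theta$ over a tile. So each ray is nowhere dense in the plane.
\end{proof}

\end{document}
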